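\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tri}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{Almost all cusped hyperbolic 3--manifolds\\ contain closed essential surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Order the orientable cusped hyperbolic 3--manifolds by the least number of tetrahedra in an ideal triangulation, as in the standard censuses. We prove that the proportion containing a closed essential surface tends to one, with superexponentially small error. In fact, for almost all of them the first Betti number exceeds the number of cusps by a linear amount. Likewise, almost all closed hyperbolic 3--manifolds obtained from the cusped census by Dehn filling with bounded coefficients are Haken.

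The proof compares two growth rates. There are at least $n^{n/8-o(n)}$ manifolds with at most $n$ tetrahedra, but at most $n^{10n/81+o(n)}$ of them have all their rational first homology carried by the cusps.
\end{abstract}

\section{Introduction}

Much of 3--manifold topology begins by cutting along an essential surface, so it is natural to ask how often a closed one exists. Burton and Tillmann \cite{BT} made this question accessible to experiment. They found such surfaces in about 21\% of the 11,031 closed manifolds in the Hodgson--Weeks census, and in about 53\% of the hyperbolic knot complements with at most 14 crossings. Homology explains very few of these surfaces: just 132 of the closed manifolds have positive first Betti number.

What happens in the limit depends on how manifolds are ordered. Dunfield and Thurston \cite[\S2.1]{DT} single out the size of a minimal triangulation as the most natural choice, and explain why it is hard to analyse: a random gluing of tetrahedra almost never has the required vertex links. This is also the ordering of the cusped censuses \cite{CHW,Bu}. We determine the limit for these censuses. It turns out that homology alone almost always supplies a surface.

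Below we state the results (\S\ref{s:results}), outline the argument (\S\ref{s:overview}), and describe the work on which it draws (\S\ref{s:earlier}).

\subsection{Summary of the results}\label{s:results}

Cusped hyperbolic 3--manifolds are connected, orientable, complete and of finite volume. Let $\cC_n$ be the set of homeomorphism types of those having a topological ideal triangulation with at most $n$ tetrahedra. If $M$ has $k$ cusps, put
\[
\beta(M)=b_1(M)-k\ \ge 0.
\]
If $\beta(M)>0$, then $M$ contains a closed non-separating essential surface.

\begin{theorem}\label{thm:cusped}
For all sufficiently large $n$, the proportion of manifolds $M\in\cC_n$ with $\beta(M)\le n/4000$ is at most $n^{-n/1000}$. In particular, the proportion containing a closed essential surface tends to one. The same holds among the one-cusped members of $\cC_n$.
\end{theorem}

So small manifolds have density zero, as do link complements in rational homology spheres. The algorithm of \cite[\S4.1]{BT} is doubly exponential in the worst case, but it begins by testing in polynomial time whether $\beta(M)>0$. For almost all manifolds it therefore stops at its first step.

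The closed census of \cite{HW} was produced by Dehn filling cusped census manifolds, and Theorem~\ref{thm:cusped} has a counterpart for manifolds produced in this way. Fix an integer $Q\ge1$, and fix any homology basis on each cusp of each manifold. Let $\cH_n$ be the set of homeomorphism types of closed hyperbolic manifolds obtained from members of $\cC_n$ by fillings whose coefficients $(p_i,q_i)$ satisfy $|p_i|,|q_i|\le Q$.

\begin{theorem}\label{thm:closed}
For all sufficiently large $n$, the proportion of manifolds in $\cH_n$ with $b_1\le n/4000$ is at most $n^{-n/1000}$. In particular, the proportion that are Haken tends to one.
\end{theorem}

Both results come from a counting theorem. Call a connected oriented triangulation \textbf{lean} if its vertex links are spheres or tori, no edge has degree one or two, and no edge of degree three meets three distinct tetrahedra. Write $\beta(\tri)$ for the first Betti number of the space $|\tri|$ obtained by gluing the tetrahedra, vertices included.

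\begin{theorem}\label{thm:count}
Let $\varepsilon>0$. For all sufficiently large $n$ and all $\beta\ge0$, the number of isomorphism classes of lean triangulations $\tri$ with at most $n$ tetrahedra and $\beta(\tri)\le\beta$ is at most
\[
n^{(10/81+\varepsilon)n+2\beta}.
\]
\end{theorem}

What matters is that $10/81<1/8$, since a known construction gives $n^{n/8-o(n)}$ members of $\cC_n$.

These results are asymptotic and say nothing at the sizes tabulated so far. They do not settle the question for closed manifolds ordered by volume or by their own minimal triangulations, nor for knots ordered by crossing number.

\subsection{Overview of the proof}\label{s:overview}

We cut the vertex links into large pieces of bounded size, treat the pieces as separate vertices, and reveal them in random order. The earlier neighbours of a new vertex fall into connected clusters in its link. Locating a cluster costs a factor of at most $n$, and almost everything else costs a bounded factor. The exponent in Theorem~\ref{thm:count} is thus controlled by the expected number of clusters.

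If the resulting complex were a simplicial manifold, this number would be at most about $n/10$. The difficulty is that the triangulations in a census are singular. Loops, multiple edges and repeated faces may occur with positive density, and the examples with exponent $1/8$ show that they do raise the count. In \S\ref{s:graphs} we bound the number of clusters in a degenerate link in terms of its second homology. In \S\ref{s:count} we show that, when $\beta$ is small, the degeneracies use up enough tetrahedra to keep the total below $n/8$. The lower bound and the deductions are in \S\ref{s:many}.

\subsection{Earlier work}\label{s:earlier}

In the Heegaard splitting model of \cite{DT}, the first Betti number vanishes with probability tending to one. Petri and Raimbault \cite{PR} analyse unconditioned random gluings of truncated tetrahedra, where the boundary has high genus. Chapuy and Perarnau \cite{CP} show that there are $2^{O(n)}n^{n/6}$ coloured triangulations of closed orientable 3--manifolds. None of these models is the uniform distribution on a cusped census.

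Counting components of lower links goes back to Brehm and K\"uhnel \cite{BK}, and averaging over orders gives the $\mu$--numbers of Bagchi and Datta \cite{BD}. The simplicial estimate just mentioned is due to Murai \cite{Mu}; Murai and Novik \cite{MN} used it to bound the rank of the fundamental group. It rests on Fogelsanger's rigidity theorem for minimal cycles \cite{Fo}. Our Lemma~\ref{lem:absorb} is an elementary relative form of these ideas, and its proof adapts Fogelsanger's contraction method.

The octahedral manifolds in \S\ref{s:many} are those of Costantino, Frigerio, Martelli and Petronio \cite{CFMP}. Distinguishing such manifolds by their canonical decompositions is standard; see \cite{CFMP,KR}.

\section{Preliminaries}

Chains and cochains have rational coefficients throughout.

\subsection{Triangulations}

A \textbf{triangulation} $\tri$ is a finite set of oriented tetrahedra whose faces are all glued in pairs by orientation reversing affine maps. A \textbf{corner} is a vertex of a tetrahedron before gluing. The \textbf{degree} of an edge is the number of edges of tetrahedra identified to form it. If there are $n$ tetrahedra and $E$ edges, then counting cells in the vertex links $L$ gives
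\begin{equation}\label{eq:euler}
E=n+\tfrac12\sum_L\chi(L).
\end{equation}
So $E\ge n$ if $\tri$ is lean.

A minimal ideal triangulation of a cusped hyperbolic 3--manifold has no edge of degree one or two; see \cite{Bu} and \cite[\S2]{JRST}. An edge of degree three in three distinct tetrahedra would allow a 3--2 move. Hence such a triangulation is lean. The remaining edges of degree three are offset by edges of higher degree, as follows.

\begin{lemma}\label{lem:three}
Let $\tri$ be lean with at least two tetrahedra. There is an injective map $e\mapsto\tau(e)$ from edges of degree three to tetrahedra such that the gluings along the triangles containing $e$
\begin{enumerate}
\item identify all four corners of $\tau(e)$; and
\item identify three edges of $\tau(e)$ with one another and with two edges of another tetrahedron.
\end{enumerate}
\end{lemma}

\begin{proof}
Some tetrahedron $\tau$ occurs twice around $e$. The two occurrences are consecutive, so two faces of $\tau$ are glued together. A fold about their common edge would give an edge of degree one. By orientability we may therefore number the corners so that the gluing is $012\to123$. It identifies all corners, and groups the edges as $\{01,12,23\}$, $\{02,13\}$ and $\{03\}$.

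The other two faces are glued to tetrahedra different from $\tau$, as $\tri$ is connected. Hence $e$ consists of $02$, $13$ and one edge of a tetrahedron $\tau'\ne\tau$. In particular $\tau$ determines $e$. The two faces of $\tau'$ at that edge are glued to $013$ and $023$. So $01$ and $23$ are identified with two different edges of $\tau'$.
\end{proof}

\subsection{Surfaces detected by homology}\label{s:homology}

Let $\tri$ be an ideal triangulation of a cusped hyperbolic manifold $M$ with $k$ cusps. Then $H_1(|\tri|)$ is the quotient of $H_1(M)$ by the peripheral classes, which span a subspace of dimension $k$ by duality. Hence $\beta(\tri)=\beta(M)$. The first homology of every Dehn filling of $M$ surjects onto this quotient, so every filling has $b_1\ge\beta(M)$.

If $\beta(M)>0$, a non-zero integral class in $H^1(M)$ vanishes on the cusps, and so is dual to a closed oriented surface. Compressing this surface as far as possible leaves a non-separating component, which is essential since $M$ is irreducible. In the same way, a closed orientable hyperbolic manifold with $b_1>0$ is Haken. See \cite[\S2.3]{BT}.

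\subsection{A dimension count}

\begin{lemma}\label{lem:proj}
Suppose each basis vector of a finite dimensional vector space carries exactly $j$ labels. Let $\pr_a$ be the coordinate projection onto the span of the basis vectors carrying $a$. Then $\sum_a\dim\pr_aI\ge j\dim I$ for every subspace $I$.
\end{lemma}

\begin{proof}
Choose $\dim I$ coordinates that are linearly independent on $I$. Then $\dim\pr_aI$ is at least the number of these that carry $a$. Now sum over $a$.
\end{proof}

\section{Components of random subgraphs}\label{s:graphs}

Graphs in this section are finite and simple, and $G[O]$ is the subgraph induced on the vertex set $O$. Keep each vertex of $G$ independently with probability $x$, and let $G_x$ be the induced subgraph. Define
\[
\sigma(G)=\int_0^1\mathbb E\,b_0(G_x)\,dx,
\]
where $b_0$ is the number of components. Adding an edge does not increase $\sigma$, and adding an isolated vertex increases it by $1/2$.

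\subsection{Contracting edges}

\begin{lemma}\label{lem:contract}
If the ends of an edge $uw$ have at least $j$ common neighbours, then
\[
\sigma(G)\le\sigma(G/uw)+\frac1{(j+2)(j+3)}\le\sigma(G-u)+\frac1{(j+2)(j+3)}.
\]
\end{lemma}

\begin{proof}
Condition on the kept vertices other than $u$ and $w$. Among the components they span, let $S_u$ and $S_w$ be the sets of those adjacent to $u$ and to $w$. Keeping only $u$ changes $b_0$ by $1-|S_u|$, and similarly for $w$. Keeping both, or keeping the merged vertex of $G/uw$, changes it by $1-|S_u\cup S_w|$. So the conditional expectation for $G$ exceeds that for $G/uw$ by
\[
x(1-x)\bigl(1-|S_u\cap S_w|\bigr).
\]
This is at most $x(1-x)$, and is non-positive if a common neighbour is kept. Integrating $x(1-x)^{j+1}$ gives the first inequality. The second holds because $G/uw$ is obtained from $G-u$ by adding edges.
\end{proof}

For $j=0,1,2$ the costs are $1/6$, $1/12$ and $1/20$. We next show that 2--chains let us add vertices at the last of these rates.

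A \textbf{triangle} of $G$ is a set of three pairwise adjacent vertices. A \textbf{cap on $O$} is a rational combination $\xi$ of oriented triangles, each having a vertex outside $O$, such that $\partial\xi$ is non-zero and supported in $G[O]$. Let $N(\xi)$ be the set of vertices of $\xi$ outside $O$.

\begin{lemma}\label{lem:absorb}
If $\xi$ is a cap on $O$, then there is a set $W$ with $O\subsetneq W\subseteq O\cup N(\xi)$ and
\[
\sigma(G[W])\le\sigma(G[O])+|W\setminus O|/20.
\]
\end{lemma}

\begin{proof}
We use induction on $|N(\xi)|$, for all $G$ and $O$ at once. We may assume that no cap $\xi'$ on $O$ has $N(\xi')\subsetneq N(\xi)$. We show that $W=O\cup N(\xi)$ works, and may suppose that $G=G[W]$.

Choose a triangle of $\xi$ containing an edge of $\partial\xi$. It has vertices $w\in O$ and $u\notin O$. The edge $uw$ does not occur in $\partial\xi$, so it lies in at least two triangles of $\xi$. Let $q\colon G\to G'=G/uw$ be the contraction, with the merged vertex named $w$. By Lemma~\ref{lem:contract}, $\sigma(G)\le\sigma(G')+1/20$.

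We claim that $G'$ has a cap on $O'$ whenever $O\subseteq O'\subsetneq W\setminus\{u\}$. Write $\xi=\xi_1+\xi_2$, where $\xi_1$ consists of the terms having a vertex outside $O'\cup\{u\}$. Then $\partial\xi_1=\partial\xi-\partial\xi_2$ has all its vertices in $O'\cup\{u\}$. So $q_*\xi_1$ is a cap on $O'$ unless $q_*\partial\xi_1=0$.

In that case, the cycle $\partial\xi_1$ is a combination of $[uw]$ and differences $[wv]-[uv]$, where $v\in O'$ is a common neighbour of $u$ and $w$. Subtracting suitable multiples of the $\partial[uwv]$ leaves a cycle supported on $uw$, which must be zero. Thus $\partial\xi_1=\partial\eta$ for a combination $\eta$ of such triangles $uwv$. Now $\xi_2+\eta$ has boundary $\partial\xi$. It is a cap on $O$ with all vertices in $O'\cup\{u\}$, contrary to our assumption. This proves the claim.

Each cap given by the claim has fewer than $|N(\xi)|$ outside vertices. Starting with $O'=O$ and applying the inductive hypothesis repeatedly, we obtain
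\[
\sigma(G')\le\sigma(G'[O])+(|N(\xi)|-1)/20.
\]
Finally $\sigma(G'[O])\le\sigma(G[O])$, since the first graph is obtained from the second by adding edges.
\end{proof}

\subsection{Degenerate surfaces}

Let $\Lambda$ be obtained from a graph $G$ by attaching 2--cells along triangles, possibly several along the same triangle. A \textbf{sheet} is a set of 2--cells that arises from a closed, connected, oriented surface glued from triangles, by a cellular map taking its triangles bijectively to these cells and sides to sides. Different vertices or edges of the surface may have the same image.

\begin{proposition}\label{prop:link}
Suppose the 2--cells of $\Lambda$ are partitioned into $s$ sheets, and let $p=\dim H_2(\Lambda)$. Suppose $G$ has $m$ vertices and $\kappa$ components, and has $y$ components after the edges lying in no 2--cell are deleted. Then
\[
9\,\sigma(G)\le \frac m2+\frac p4+s+y+3\kappa.
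\]
\end{proposition}

\begin{proof}
A \textbf{circuit} is a minimal set of 2--cells supporting a non-zero cycle. Choose a maximal set of cells with independent boundaries. Each of the other $p$ cells determines a circuit, and the corresponding cycles form a basis of $H_2(\Lambda)$. Each cell occurs in the fundamental cycle of its sheet, so it lies in one of these $p$ circuits.

We grow a vertex set $O$ from the empty set, always using the first available step in this list.
\begin{enumerate}
\item[(a)] If one of the $p$ circuits has a cell with all vertices in $O$, and also has a vertex outside $O$, add all its vertices.
\item[(b)] If a 2--cell has exactly two vertices in $O$, add the third.
\item[(c)] If a 2--cell has exactly one vertex in $O$, add a second.
\item[(d)] Add a vertex adjacent to $O$.
\item[(e)] Add any vertex.
\end{enumerate}
In (a), the part of the cycle on the cells not contained in $O$ has non-zero boundary, by minimality, and so gives a cap on $O$. By repeated use of Lemma~\ref{lem:absorb}, the step increases $9\sigma(G[O])$ by at most $9/20<1/2$ per vertex. By Lemma~\ref{lem:contract}, the increase is at most $\frac12+\frac14$ in (b), and at most $\frac12+1$ in (c) and (d). In (e) it is $\frac12+1+3$.

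After step (b), step (a) completes a circuit that was not previously contained in $O$. So (b) occurs at most $p$ times. After step (c), steps (a) and (b) complete a new sheet, since its cells are connected through edges. So (c) occurs at most $s$ times. Whenever (d) or (e) is used, $O$ is a union of some of the $y$ components in the statement, and the step begins another. So these two steps occur at most $y$ times in all. Step (e) occurs $\kappa$ times. Adding up proves the inequality.
\end{proof}

\section{Counting triangulations with little homology}\label{s:count}

Fix $0<\delta<1/8$, and let $\tri$ be a lean triangulation with $n\ge1/\delta$ tetrahedra. The constants implied by $O(\delta n)$ are absolute. The word \emph{bounded} means bounded in terms of $\delta$ alone.

\subsection{Labelling the corners}

Let $H$ be the graph on the $4n$ corners in which two corners are adjacent if they lie in the same tetrahedron or are matched by a face gluing. It is connected, and its degrees are at most six.

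\begin{lemma}\label{lem:label}
The corners can be labelled so that:
\begin{enumerate}
\item there are at most $5\delta n$ labels, each used on a bounded number of corners;
\item the corners with any given label span a connected subgraph of $H$;
\item all but at most $\delta n$ face gluings preserve labels.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the standard consequence of the separator theorems \cite{LT,GHT}: for every $\eta>0$, a graph on a sphere or torus can be broken into components of size at most $A(\eta)$ by deleting at most a fraction $\eta$ of its vertices. Apply this with $\eta=\delta/12$ to the cubic graphs dual to the vertex links, and regard each deleted vertex as a piece by itself. This partitions the corners into connected pieces of bounded size, and at most $\delta n$ face gluings match corners from different pieces.

Contracting the pieces in $H$ gives a connected graph of bounded degree. In it, choose a maximal set of centres at pairwise distances greater than $2/\delta$. Assign each piece to a nearest centre by a breadth first search, and use one label for each centre. The resulting classes are connected and have radius at most $2/\delta$, so have bounded size. If there is more than one class, each contains the ball of radius $1/\delta$ about its centre, and hence at least $1/\delta$ pieces. So there are at most $\max(1,4\delta n)$ labels.
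\end{proof}

Undo the gluings that do not preserve labels. The sides of the resulting free faces are paired by walking around the edges, so these faces form a closed oriented surface. Attach the cone on this surface, using one new tetrahedron for each free face, and give each apex the new label $\infty$. This yields a triangulation $\tri^*$ with $n+O(\delta n)$ tetrahedra in which every gluing preserves labels.

An edge of $\tri^*$ is \textbf{new} if it lies in one of the added tetrahedra, and \textbf{old} otherwise. There are $O(\delta n)$ new edges. An old edge is an edge of $\tri$ with all gluings around it intact. Each edge of $\tri$ gives rise to at least one edge of $\tri^*$, so $\tri^*$ has at least $n$ edges. An edge is a \textbf{loop} if its ends have the same label.

\begin{lemma}\label{lem:cocycles}
The space of 1--cocycles on $\tri^*$ that vanish on all loops has dimension at most $\beta(\tri)+O(\delta n)$.
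\end{lemma}

\begin{proof}
The cocycles that also vanish on new edges form a subspace of codimension $O(\delta n)$. Extension by zero embeds this subspace in the cocycles of $\tri$, without changing the value on any edge of any tetrahedron of $\tri$. Suppose such a cocycle is the coboundary of a function $f$ on the vertices of $\tri$. Then $f$ agrees on any two corners that are adjacent in $H$ and have the same label. By Lemma~\ref{lem:label}(2), $f$ depends only on the label. So the map from our subspace to $H^1(|\tri|)$ has kernel of dimension at most $5\delta n$.
\end{proof}

Let $K$ be the simplicial complex whose simplices are the sets of at most three labels occurring together in a tetrahedron of $\tri^*$. The link of a label $a$ in $K$ is a graph $G_a$. The next three subsections prove the main estimate.

\begin{proposition}\label{prop:main}
$\displaystyle\sum_a\sigma(G_a)\le\frac{10}{81}\,n+\frac53\,\beta(\tri)+O(\delta n)$.
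\end{proposition}

\subsection{Collapsing degenerate tetrahedra}

A triangle or tetrahedron of $\tri^*$ is \textbf{proper} if its labels are distinct. Let $V$ be the number of proper tetrahedra. Let $t_{211}$, $t_{22}$, $t_{31}$ and $t_4$ be the numbers of tetrahedra with label patterns $aabc$, $aabb$, $aaab$ and $aaaa$.

A tetrahedron of type $aabc$ has two proper faces, and they have the same labels. Passing from one to the other through these tetrahedra arranges the proper triangles into \textbf{strings}. A string is either \textbf{closed}, or is \textbf{open} with its two ends on faces of proper tetrahedra. An open string may consist of a single triangle. There are $2V$ open strings. Let $R$ be the number of closed ones.

We use two complexes built from these.

The first is a triangulation $U$, possibly empty or disconnected. It consists of the proper tetrahedra, with the faces at the ends of each open string glued by the map that preserves labels. This map reverses orientation, because the two proper faces of a tetrahedron of type $aabc$, oriented by their labels, have opposite signs in its boundary. Suppose $U$ has $Y$ vertices and $C$ components. Let $U^+$ be the disjoint union of $U$ and one triangle for each closed string, and let $B$ be its number of edges. By \eqref{eq:euler}, and since each component of $U$ carries at least four labels,
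\begin{equation}\label{eq:U}
B\le V+Y+3R,\qquad Y\ge4C.
\end{equation}

The second complex, $X$, has the labels as vertices, the strings as triangles, and the proper tetrahedra as 3--cells. Its edges are the classes of non-loop edges of $\tri^*$ under the equivalence relation generated by identifying the two non-loop sides of each triangle with pattern $aab$. Corresponding sides of the triangles in a string are equivalent, so $X$ is well defined. There is a map $U^+\to X$ that is bijective on triangles and tetrahedra. There is also a surjection from the 2--skeleton of $X$ to $K$.

Let $E_X$ and $E_K$ be the numbers of edges of $X$ and $K$, and let $z$ be the dimension of the space of 1--cocycles of $X$. Cocycles of $K$ pull back injectively to $X$. Cocycles of $X$ pull back injectively to cocycles of $\tri^*$ vanishing on loops. Hence Lemma~\ref{lem:cocycles} gives
\begin{equation}\label{eq:z}
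z\le\beta(\tri)+O(\delta n).
\end{equation}

The 1--coboundaries of $U^+$ form a space of dimension $Y-C+2R$. So requiring a 1--cochain of $X$ to pull back to a coboundary imposes at most $B-(Y-C+2R)$ linear conditions. Every solution is a cocycle of $X$, and therefore
\begin{equation}\label{eq:B}
E_X+Y-C+2R\le B+z.
\end{equation}

\subsection{Cycles in the links}

For each label $a$, form $\Lambda_a$ from $G_a$ by attaching one 2--cell for each proper tetrahedron carrying $a$, along its other three labels. The links of the vertices of $U$ labelled $a$ partition these cells into sheets. Let $m_a,p_a,s_a,y_a,\kappa_a$ be the quantities in Proposition~\ref{prop:link}. Then $\sum m_a=2E_K$ and $\sum s_a=Y$.

\begin{lemma}\label{lem:split}
We have $\sum\kappa_a\le2z$ and $\sum y_a\le2(z+R)$.
\end{lemma}

\begin{proof}
In the 1--skeleton of $K$, split each vertex $a$ into one vertex for each component of $G_a$, distributing the edges at $a$ accordingly. The resulting graph has $\sum\kappa_a$ vertices, none isolated. So its coboundaries form a space of dimension at least $\frac12\sum\kappa_a$. They are cocycles of $K$, since the boundary of each triangle is still a closed path after splitting. This proves the first inequality.

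For the second, split $a$ according to the $y_a$ components instead. The coboundaries now form a space of dimension at least $\frac12\sum y_a$. They satisfy the cocycle condition on each triangle of $K$ that comes from a proper tetrahedron. Every other triangle of $K$ comes from a closed string, so at most $R$ conditions remain.
\end{proof}

\begin{lemma}\label{lem:cycles}
Let $P=\sum p_a$. Then
\[
P/4\le Y+(E_X-E_K)+3(V+R-E_X+z).
\]
\end{lemma}

\begin{proof}
Order the labels, and orient all cells accordingly. For $i=1,2$ let $N_i$ be the kernel of the surjection $C_i(X)\to C_i(K)$. Put
\[
I=\partial N_2,\qquad J=\{\xi\in C_3(X)\mid\partial\xi\in N_2\},\qquad h=\dim N_2-\dim I.
\]
Since $I\subseteq N_1$, we have $\dim I\le E_X-E_K$.

The 2--cycles of $X$ form a space of dimension $2V+R-(E_X-z)$. It contains the $h$--dimensional space of cycles in $N_2$, and the space $\partial C_3(X)$. These two subspaces meet in $\partial J$. As $J$ contains the kernel of $\partial$, the codimension of $\partial J$ in $\partial C_3(X)$ is $V-\dim J$. Hence
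\begin{equation}\label{eq:h}
h\le\dim J+V+R-E_X+z.
\end{equation}

Let $\pr_a$ project chains of $X$ onto the cells carrying $a$. Then $\pr_a\partial\pr_a=\pr_a\partial$. The space $N_2$ is a direct sum over triples of labels, so $\pr_aN_2\subseteq N_2$ and $\sum_a\dim\pr_aN_2=3\dim N_2$. With the induced orientations on the link,
\[
H_2(\Lambda_a)=\{\xi\in\pr_aC_3(X)\mid\pr_a\partial\xi\in N_2\}.
\]
This contains $\pr_aJ$, so Lemma~\ref{lem:proj} gives $\dim J\le P/4$.

Now consider the map $\pr_a\partial$ on $H_2(\Lambda_a)$. Its kernel consists of the 2--cycles in the links of the vertices of $U$ labelled $a$, and so has dimension $s_a$. Its image lies in the kernel of the surjection $\pr_a\partial\colon\pr_aN_2\to\pr_aI$. Thus
\[
p_a\le s_a+\dim\pr_aN_2-\dim\pr_aI.
\]
Summing over $a$ and applying Lemma~\ref{lem:proj} to $I$ gives
\[
P\le Y+3(\dim I+h)-2\dim I\le Y+(E_X-E_K)+3h.
\]
The lemma follows on substituting \eqref{eq:h} and $\dim J\le P/4$.
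\end{proof}

Sum the inequality of Proposition~\ref{prop:link} over the labels. The last two lemmas give
\[
9\sum_a\sigma(G_a)\le E_K+\frac P4+Y+2R+8z\le3V-2E_X+2Y+5R+11z.
\]
Define $g=V+B-2E_X$. Using \eqref{eq:B} to eliminate $Y$, we obtain
\begin{equation}\label{eq:cost}
9\sum_a\sigma(G_a)\le V+2g+R+2C+13z.
\end{equation}
Moreover, \eqref{eq:B} and \eqref{eq:U} give
\begin{equation}\label{eq:g}
g\ge V-B+2(Y-C+2R-z)\ge Y-2C-2z\ge2C-2z.
\end{equation}

\subsection{Counting tetrahedra}

It remains to compare the right side of \eqref{eq:cost} with $n$. This is where the conditions on edge degrees are used. Let $t$ be the number of tetrahedra of type $aabc$ on open strings.

\begin{lemma}\label{lem:budget}
$V+2g+R+t/2\le n+O(\delta n)$.
\end{lemma}

\begin{proof}
Let $\tri^*$ have $E^*$ edges, of which $\ell$ are loops. We first claim that
\begin{equation}\label{eq:loops}
4\ell\le t_{211}+2t_{22}+3t_{31}+6t_4+O(\delta n).
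\end{equation}
The sum on the right is the total degree of the loops. Apart from $O(\delta n)$ new edges, any edge of degree less than four is an old edge $e$ of degree three. The gluings around $e$ are intact. So by Lemma~\ref{lem:three}, $\tau(e)$ has a single label, and three of its edges belong to a loop $e'$ of degree at least five. If $j\ge1$ edges $e$ give the same $e'$, then $e'$ has degree at least $\max(5,3j)\ge4+j$. This proves \eqref{eq:loops}.

Next we construct a compact surface $\Sigma$. For each non-loop edge take its dual polygon, which has one side for each incidence with a triangle and one vertex for each incidence with a tetrahedron. Each triangle with pattern $aab$ accounts for two sides. Glue these together, matching the endpoints that belong to the same tetrahedron face.

The components of $\Sigma$ are the edges of $X$. Its boundary sides come from proper triangles. Following them along strings and through proper tetrahedra shows that the boundary circles of $\Sigma$ correspond to the edges of $U^+$. Therefore $\chi(\Sigma)\le2E_X-B$, that is, $g\le V-\chi(\Sigma)$.

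On the other hand, $\Sigma$ has $E^*-\ell$ faces and $\frac12(2t_{211}+4t_{22}+3t_{31})$ interior edges. It has one interior vertex for each tetrahedron of type $aabb$ or $aaab$. The boundary contributes nothing to the Euler characteristic, so
\[
\chi(\Sigma)=E^*-\ell-t_{211}-t_{22}-\tfrac12t_{31}.
\]
Recall that $E^*\ge n$ and $V+t_{211}+t_{22}+t_{31}+t_4=n+O(\delta n)$. Using \eqref{eq:loops}, we get
\[
g\le\ell-\tfrac12t_{31}-t_4+O(\delta n)
\le\tfrac14t_{211}+\tfrac12t_{22}+\tfrac14t_{31}+\tfrac12t_4+O(\delta n).
\]
Hence $V+2g+\frac12t_{211}\le n+O(\delta n)$.

Finally, if a closed string passes through just one tetrahedron $aabc$, then the edge $bc$ has degree one and so is new. Thus $t_{211}\ge t+2R-O(\delta n)$.
\end{proof}

\begin{lemma}\label{lem:components}
$14C\le V+5t+14z+O(\delta n)$.
\end{lemma}

\begin{proof}
Suppose a component $U_i$ of $U$ has $V_i$ tetrahedra, and its strings pass through $t_i$ tetrahedra of type $aabc$. It suffices to show that $V_i+5t_i\ge14$ with at most $z+O(\delta n)$ exceptions. In an exception, either $t_i\le1$, or $t_i=2$ and $V_i\le3$.

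Call a triangle of $U$ \textbf{plain} if its string is a single triangle of $\tri^*$, and call an edge of $U$ plain if all triangles containing it are. A plain edge is an edge of $\tri^*$ of the same degree, surrounded by proper tetrahedra. No other edge of $U^+$ has the same image in $X$.

If $t_i\le1$, then $U_i$ has at most one triangle that is not plain, and so has a vertex at which all edges are plain. The coboundary of this vertex defines a non-zero cocycle of $X$. Different components give cocycles with disjoint supports. So this case occurs at most $z$ times.

Now suppose $t_i=2$ and $V_i\le3$. The label sets of the tetrahedra of $U_i$ sum to a simplicial 3--cycle modulo two. A non-zero such cycle has at least five simplices, so the label sets cancel in pairs. Hence $U_i$ consists of two tetrahedra with the same labels, glued along all four faces. At least two of its four triangles are plain, and their common edge is a plain edge of degree two. This edge is new, so this case occurs $O(\delta n)$ times.
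\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
We omit additive errors of size $O(\delta n)$. By \eqref{eq:cost} and Lemma~\ref{lem:budget},
\[
9\sum_a\sigma(G_a)\le n+(2C-t/2)+13z.
\]
Lemma~\ref{lem:components}, inequality \eqref{eq:g} and Lemma~\ref{lem:budget} give, in turn,
\[
9(2C-t/2)\le V+4C+t/2+14z\le V+2g+t/2+18z\le n+18z.
\]
So $9\sum\sigma(G_a)\le\frac{10}9n+15z$, and \eqref{eq:z} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}

Suppose $\beta(\tri)\le\beta$, and let $\Gamma$ be the 1--skeleton of $K$ with $\infty$ removed. It has $N\le n$ vertices, and its degrees are at most some bounded number $D$.

Order the vertices of $\Gamma$ by giving them independent uniform times in $[0,1]$. Let $S_a$ be the number of components of the subgraph of $G_a-\infty$ induced on the labels earlier than $a$. Conditioning on the time of $a$ shows that $\mathbb E\,S_a=\sigma(G_a-\infty)$. Deleting a vertex raises $\sigma$ by at most its degree, and only $O(\delta n)$ triangles of $K$ contain $\infty$. So by Proposition~\ref{prop:main}, some order has
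\[
\sum_aS_a\le S:=\tfrac{10}{81}n+\tfrac53\beta+O(\delta n).
\]
We now reconstruct $\tri$ in three stages.

\textbf{The graph.}
Choose $N$, and build $\Gamma$ one vertex at a time in this order. The earlier neighbours of $a$ form $S_a\le D$ sets. Each has at most $D$ elements and is connected in the graph already built, because edges of $G_a-\infty$ are edges of $\Gamma$. Such a set is specified by one of its vertices, for which there are at most $n$ choices, and a bounded number of further choices. Hence there are at most $A_1^n\,n^S$ possibilities for $\Gamma$, with $A_1$ bounded.

\textbf{The tetrahedra.}
The labels of a tetrahedron of $\tri$ form an ordered quadruple of vertices of $\Gamma$ that are pairwise equal or adjacent. There are at most $n(D+1)^3$ such quadruples. So there are at most $2^{n+n(D+1)^3}$ multisets of $n$ labelled tetrahedra.

\textbf{The gluings.}
For each face, record whether its gluing preserves labels. If it does, there are boundedly many possibilities for it, as each label is used on boundedly many corners. There are at most $2\delta n$ other faces, with at most $24n$ possibilities each.

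Altogether there are at most $A_2^n\,n^{S+2\delta n}$ triangulations with exactly $n$ tetrahedra, with $A_2$ bounded. Choose $\delta$ so that the error terms in the exponent total at most $\varepsilon n/2$. For large $n$, the remaining factor $n^{\varepsilon n/2}$ absorbs $A_2^n$, the sum over all sizes up to $n$, and the finitely many triangulations with fewer than $1/\delta$ tetrahedra. \qed

\section{Proportions in the censuses}\label{s:many}

\subsection{Many one-cusped manifolds}

We recall the construction of \cite{CFMP}, and include the count that we need.

Colour the faces of a regular ideal octahedron black and white in a chequerboard pattern, and double it along the black faces. All dihedral angles are right angles, so the result is an oriented hyperbolic \textbf{block} whose boundary consists of four totally geodesic thrice-punctured spheres. The block has six annular cusps, one joining each pair of these spheres. Use cusp cross-sections invariant under the symmetries of the octahedron, scaled so that each vertex contributes a unit square. Each annulus then has circumference two and height one.

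Let $\Theta$ be a connected 4--regular graph with $m$ vertices, allowing loops and multiple edges. Take a block for each vertex, and glue two boundary spheres for each edge. Any bijection between the punctures of the two spheres is realised by an orientation reversing isometry, and this respects the white triangles and the cusp cross-sections. Every choice of bijections therefore gives a cusped hyperbolic manifold tiled by $2m$ octahedra. An octahedron splits into four ideal tetrahedra without subdividing its faces, so the manifold lies in $\cC_{8m}$.

Its cusps correspond to cycles of annuli. If two punctures of a glued sphere lie in different cusps, compose the bijection with their transposition. This merges the two cycles and leaves the others unchanged. When no such sphere remains, there is only one cusp, as $\Theta$ is connected. Call the resulting manifold $M_\Theta$.

\begin{lemma}\label{lem:many}
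For $m\ge3$, there are at least $m!/(4m\,8^m)$ homeomorphism types among the manifolds $M_\Theta$.
\end{lemma}

\begin{proof}
A permutation $\pi$ of $\mathbb Z/m$ gives a connected 4--regular graph with edges $\{i,i+1\}$ and $\{i,\pi(i)\}$. From the abstract graph we can recover $\pi$ by choosing the edges of the cycle, the numbering along it, and the directions of the other edges. There are at most $4^m\cdot2m\cdot2^m$ choices. So there are at least $m!/(2m\,8^m)$ graphs up to isomorphism.

In the universal cover of $M_\Theta$, the chosen horoballs are invariant under the full symmetry group of the regular octahedral tiling. Hence this tiling is the Epstein--Penner decomposition \cite{EP}. As there is one cusp, Mostow--Prasad rigidity shows that the tiling is determined by the homeomorphism type of $M_\Theta$. It has only two chequerboard colourings, and the coloured tiling determines the blocks and $\Theta$. So at most two graphs give the same manifold.
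\end{proof}

\subsection{Cusped manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:cusped}]
Take $m=\lfloor n/8\rfloor$ in Lemma~\ref{lem:many}. Then $\cC_n$ has at least $n^{n/8-o(n)}$ one-cusped members. A manifold is determined by any of its minimal ideal triangulations, and these are lean. So by Theorem~\ref{thm:count} and \S\ref{s:homology}, the number of $M\in\cC_n$ with $\beta(M)\le n/4000$ is at most
\begin{equation}\label{eq:few}
n^{(10/81+1/2000)n+o(n)}.
\end{equation}
The theorem follows, since
\[
\frac18-\frac{10}{81}-\frac1{2000}=\frac1{648}-\frac1{2000}>\frac1{1000}.\qedhere
\]
\end{proof}

\subsection{Closed manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
By \S\ref{s:homology}, a member of $\cH_n$ with $b_1\le n/4000$ is a filling of some $M\in\cC_n$ with $\beta(M)\le n/4000$. Each such $M$ has at most $4n$ cusps, and so at most $(2Q+1)^{8n}$ permitted fillings. Hence \eqref{eq:few} also bounds the number of these closed manifolds. It remains to show that $|\cH_n|\ge n^{n/8-o(n)}$.

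Let $m=\lfloor n/8\rfloor$. The cusp torus of $M_\Theta$ has area $12m$ and a slope of length two. Every other slope therefore has length at least $6m$. Its \textbf{normalised length}, measured after scaling the torus to have area one, is at least $\sqrt{3m}$. One of the two basis slopes is such a slope, and we fill along it.

Hodgson and Kerckhoff \cite{HK} proved that filling a one-cusped hyperbolic manifold along a slope of normalised length $L>7.5832$ gives a hyperbolic manifold of smaller volume in which the core is a geodesic. They also bound the length of this geodesic by a universal function of $L$ that tends to zero as $L\to\infty$. So for large $n$, each $M_\Theta$ is the complement of a geodesic in a member of $\cH_n$ of volume $O(n)$, and this geodesic is shorter than any given positive constant.

Sufficiently short simple closed geodesics have disjoint Margulis tubes whose volumes are bounded below. A manifold of volume $O(n)$ therefore contains only $O(n)$ of them, and so arises in this way from only $O(n)$ homeomorphism types $M_\Theta$. Lemma~\ref{lem:many} now gives the required lower bound.
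\end{proof}

\end{document}
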